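\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{exam}{Example}

\def\mZ{\mathbb Z} \def\mQ{\mathbb Q} \def\mF{\mathbb F}
\def\Zp{\mathbb Z_{(p)}} \def\cP{\mathcal P} \def\cM{\mathcal M}
\def\al{\alpha} \def\be{\beta} \def\ga{\gamma} \def\Ga{\Gamma}
\def\La{\Lambda} \def\ol{\overline}
\DeclareMathOperator{\Sq}{Sq} \DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext} \DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mat}{Mat} \DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ker}{Ker}

\title{On Eilenberg--Mac Lane functors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf Abstract}.
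We describe the integral homology of the spaces $K(A,n)$, $n\ge2$, as a functor of the abelian group $A$, in all dimensions and at all primes. The description is explicit and involves no passage to an associated graded functor. We also prove that a polynomial functor of any degree has projective dimension $0$, $1$ or $\infty$, and that from degree $4$ on polynomial functors are not determined by their localizations, as Drozd expected.

\tableofcontents

\section*{Introduction}

Eilenberg and Mac Lane \cite{em} invented polynomial functors in order to say how the groups $H_i(K(A,n);\mZ)$ depend on $A$, and they did so for small $i$. One might hope to continue by classifying polynomial functors and then finding these ones in the list. Drozd \cite{dr} showed that this cannot work, since the classification is wild already in degree $3$. So the functors which gave rise to the theory have to be described directly. This is the aim of the present paper.

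The \emph{groups} were computed by Cartan \cite{ca}. For each prime he found a small complex with the required homology, but it is built from a decomposition of $A$ into cyclic groups and comes with no action of homomorphisms. Invariant presentations by infinite families of generators and relations are given in \cite[Exp.~11]{ca} and in the theses of Hamsher \cite{ha} and Decker \cite{de}. Homology modulo $p$ is understood functorially (cf.~\cite{ca,to}). The explicit identification of the integral functors was pursued by Breen \cite{br} and by Breen, Mikhailov and Touz\'e \cite{bmt}. The last paper is the closest to ours. For free $A$ it describes all the homology of $K(A,3)$ and the components of weight at most $4$ of the homology of any $K(A,n)$. For the general case it proposes a conjectural answer up to a filtration. We know of no explicit description beyond these cases.

We give one for all $n\ge2$, all $i$ and all $A$. The main result is Theorem~\ref{main}. The complex in it is Cartan's, and so is the idea of mapping its elementary pieces to the chains of $K(A,n)$ by means of classes modulo $p$. What we add is a rule by which homomorphisms act on this complex, and a proof that the rule is correct up to chain homotopy. For odd $p$ the rule is linear. For $p=2$ it has a quadratic term, which cannot be omitted. The proof rests on Dold's homotopy invariance of symmetric powers \cite{do} and on the cohomology modulo $p$, which we put into a suitable form in Section~\ref{s2}. As the result holds on the chain level, it also gives homology and cohomology with coefficients, and the Pontryagin product.

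In Section~\ref{s4} we deduce a formula for the integral homology. In Section~\ref{s5} we show that for free $A$ it only involves the duals of the de Rham and Koszul complexes, and that it gives the derived functors of every symmetric or divided power. We do not treat $n=1$ (cf.~\cite{br,ha}), and we make no claim about higher coherence of our homotopies. Section~\ref{s6} is independent of the rest. It settles, in all degrees, two questions on polynomial functors raised by the results of \cite{dr}.

\section{Generalities}\label{s1}

In Sections \ref{s1}--\ref{s5}, $p$ is a prime, $n\ge2$, and $A,A'$ are finitely generated abelian groups. Homology commutes with direct limits, so nothing is lost by the last restriction. We put ${}_pA=\{a\in A\mid pa=0\}$.

A \emph{complex} is a non-negatively graded complex of free $\Zp$-modules. For a complex $B$ put $\ol B=B/pB$. Let $\partial:H_{i+1}(\ol B)\to H_i(B)$ be the connecting map, induced by $d/p$, and let the Bockstein $\be$ be its reduction modulo $p$.

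A \emph{$\Ga$-algebra} is a complex $B$ with a structure of graded commutative differential algebra such that $\ga_k(x)=x^k/k!$ lies in $B$ whenever $x$ has positive even degree. Odd elements of $B$ have square zero, and
\begin{gather*}
\ga_k(x+y)=\sum_{i+j=k}\ga_i(x)\ga_j(y),\qquad d\ga_k(x)=\ga_{k-1}(x)\,dx,\\
\ga_k(uv)=0\quad\text{for odd $u,v$ and }k\ge2 .
\end{gather*}
The operations $\ga_k$ pass to $\ol B$. We need two standard examples.

\begin{itemize}
\item If $P$ is a complex concentrated in positive degrees, let $\Ga(P)$ be the tensor product of the exterior algebra of its odd part and the divided power algebra of its even part. Every chain map $a$ from $P$ to a $\Ga$-algebra extends uniquely to a homomorphism $\tilde a$ defined on $\Ga(P)$. The same tensor product defines the \emph{free divided power algebra} $\Ga(V)$ of a graded $\mF_p$-space $V$.
\item If $R$ is a simplicial commutative $\Zp$-algebra with free terms, its normalized complex $NR$ is a $\Ga$-algebra under the shuffle product. Indeed, for $x$ of positive even degree, the symmetric group of degree $k$ permutes freely the shuffles occurring in $x^k$ without changing the corresponding terms.
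\end{itemize}

\begin{lemma}\label{hom}
If chain maps $a,a':P\to NR$ are homotopic, so are $\tilde a,\tilde a':\Ga(P)\to NR$.
\end{lemma}
\begin{proof}
Let $KP$ be the simplicial module corresponding to $P$ under the Dold--Kan equivalence, and let $S$ denote the symmetric algebra, applied termwise. The map $a$ gives a map $KP\to R$, hence a map of simplicial rings $\hat a:S(KP)\to S(R)\to R$. The inclusion $P\subset NS(KP)$ extends to $j:\Ga(P)\to NS(KP)$, and $\tilde a=N\hat a\circ j$ by the uniqueness of extensions. Homotopic chain maps give simplicially homotopic maps $KP\to R$, and a functor applied termwise preserves simplicial homotopies \cite{do}. So $N\hat a$ and $N\hat a'$ are homotopic.
\end{proof}

The \emph{Moore complex} $M_t$, $t\ge2$, has a basis $y,x$ with $\deg y=t$ and $dy=px$. A chain map $M_t\to B$ is the same as an element $c\in B_t$ with $dc\in pB$. A homotopy changes $c$ by an arbitrary element of $dB_{t+1}+pB_t$. Hence the homotopy classes of chain maps are given by
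\begin{equation}\label{moore}
[M_t,B]=H_t(\ol B).
\end{equation}
Together with Lemma~\ref{hom}, this shows that the $\ga_k$ are well defined on $H_*(\ol{NR})$. They commute with maps of simplicial rings, and $\be\ga_k(x)=\ga_{k-1}(x)\be x$.

Let $K(A,n)$ be the usual simplicial abelian group, and put
$$C(A)=N\Zp[K(A,n)],\qquad E=E(A)=H_*(K(A,n);\mF_p).$$
Recall that $H_nC(A)=A_{(p)}$ and $H_{n+1}C(A)=0$. Let $P(A)=(P_1\to P_0)$ be a minimal free resolution of $A_{(p)}$, placed in degrees $n+1$ and $n$. Since $\Ext(A_{(p)},H_{n+1}C(A'))=0$, the universal coefficient theorem gives
\begin{equation}\label{bottom}
[P(A),C(A')]=\Hom(A_{(p)},A'_{(p)}).
\end{equation}
We identify $P_0/pP_0$ with $A/pA=E_n$. Using $d/p$, we identify $P_1/pP_1$ with ${}_pA=E_{n+1}$.

\section{Homology modulo $p$}\label{s2}

Let $\cP^s$ be the reduced Steenrod power, with $\cP^s=\Sq^{2s}$ if $p=2$. A \emph{word} is an operation
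$$w=\cP^{s_1}\be^{\varepsilon_1}\cP^{s_2}\cdots\be^{\varepsilon_{k-1}}\cP^{s_k},\qquad
s_k\ge1,\quad s_j\ge ps_{j+1}+\varepsilon_j,$$
where $k\ge1$ and $\varepsilon_j\in\{0,1\}$. We call $k$ its \emph{length} and denote its degree by $|w|$. Write $w=\cP^{s_1}w'$ and put $e(w)=2s_1-|w'|$.

\begin{defin}
An \emph{index} is a pair $\al=(m,w)$, where $m\in\{n,n+1\}$ and $w$ is a word with $e(w)<m$. Put $|\al|=m+|w|$ and
$$A_\al=A/pA\ \text{ if }m=n,\qquad A_\al={}_pA\ \text{ if }m=n+1.$$
The index is \emph{even} or \emph{odd} according to the parity of $|\al|$. It is \emph{critical} if $p=2$ and $e(w)=m-1$. Critical indices are odd.
\end{defin}

Write $H^*=H^*(K(A,n);\mF_p)$. We use the following classical result. It is usually stated for cyclic groups, and the general case follows by the K\"unneth formula.

\begin{theorem}[Serre \cite{se}, Cartan \cite{ca}]\label{sc}
The algebra $H^*$ is free graded commutative (polynomial if $p=2$) on the subspace
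$$V^*=H^n\oplus H^{n+1}\oplus\bigoplus_{(m,w)}wH^m\oplus\bigoplus_{(m,w)\text{ \rm non-critical}}\be wH^m,$$
where the sums run over indices. The displayed operations $w$ and $\be w$ are injective on $H^m$.
\end{theorem}

This subspace and its decomposition are natural in $A$. It consists of primitive elements, because $H^n$ and $H^{n+1}$ do for reasons of degree. The Bockstein maps $H^n$ to $H^{n+1}$. It kills $H^{n+1}$, whose elements are reductions of integral classes. The only summands which it does not map into $V^*$ are the critical ones, where
\begin{equation}\label{crit}
\be wc=(w'c)^2\qquad(c\in H^m).
\end{equation}
For $p=2$, the rule $(m,w)\mapsto w'H^m$ is a bijection from the critical indices to the summands of $V^*$ of odd degree. Indeed, let $w'H^m$ be a summand of odd degree $t$, so $t\ge3$. The condition on the excess says that the first Steenrod square in $w'$, if there is one, has exponent at most $(t-1)/2$. Thus $\Sq^{t-1}w'$ is a word, and it is critical. Conversely, the tail $w'$ of a critical word has excess less than $m$, and $m+|w'|=2s_1+1$.

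The space $V$ of primitive elements of the Hopf algebra $E$ is dual to the indecomposables of $H^*$, that is, to $V^*$. So there is a natural decomposition
$$V=V_n\oplus V_{n+1}\oplus\bigoplus_\al V_\al\oplus\bigoplus_{\al\text{ non-critical}}Y_\al .$$
Here $V_n=A/pA$ and $V_{n+1}={}_pA$, while $V_\al$ and $Y_\al$ are copies of $A_\al$ of degrees $|\al|$ and $|\al|+1$. After a choice of signs, $\be$ is the identity map $Y_\al\to V_\al$, the obvious map $V_{n+1}\to V_n$, and zero on the other summands.

Let $p=2$, and let $U$ be the odd part of $V$. The bijection above identifies each summand of $U$ with a critical $V_\al$. This gives a natural isomorphism
$$\theta:U\to\bigoplus_{\al\text{ critical}}V_\al,$$
which takes degree $t$ to degree $2t-1$. The elements of $H^*$ are polynomials in the linear forms on $V$. For $u\in U$ of degree $t$, let $q(u)\in E_{2t}$ be the functional which evaluates at $u$ the quadratic component of such a polynomial. Clearly $q$ is natural.

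\begin{prop}\label{modp}
Choose a basis in each summand of $V$.
\begin{enumerate}
\item If $p$ is odd, then $E=\Ga(V)$.
\item If $p=2$, then $E$ is the free divided power algebra on the basis of $V$ and the elements $q(u)$, where $u$ runs through the basis of $U$. For all $u,u'\in U$ of the same degree,
\begin{equation}\label{q}
q(u+u')=q(u)+q(u')+uu',\qquad \be q(u)=\theta u+u\,\be u .
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
We begin with \eqref{q}. As $V^*$ is primitive, a product $uu'$ of elements of $V$ vanishes on monomials which are not quadratic. On $vv'$, where $v,v'\in V^*$, it takes the value $u(v)u'(v')+u(v')u'(v)$. This gives the first formula.

For the second, evaluate $q(u)$ on $\be z$, where $z$ is a monomial. If $z$ is a generator, we get $(\theta u)(z)$ by \eqref{crit}. If $z=vv'$, we get $(\be u)(v)u(v')+u(v)(\be u)(v')$. Longer monomials give $0$. This proves \eqref{q}. Evaluating $q(u)$ on a product, we also see that
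$$\Delta q(u)=q(u)\otimes1+u\otimes u+1\otimes q(u).$$

For a basis element $v\in V$ define $z_k(v)\in E$ as follows:
\begin{itemize}
\item $z_k(v)=\ga_k(v)$ for all $k\ge0$, if $v$ is even;
\item $z_0(v)=1$ and $z_1(v)=v$ only, if $v$ and $p$ are odd;
\item $z_{2k}(v)=\ga_k(q(v))$ and $z_{2k+1}(v)=v\ga_k(q(v))$ for all $k\ge0$, if $v$ is odd and $p=2$.
\end{itemize}
The coproduct and the two inclusions of $E$ in $E\otimes E$ come from maps of simplicial rings, so they commute with divided powers. Hence in all three cases
$$\Delta z_k(v)=\sum_{i+j=k}z_i(v)\otimes z_j(v).$$
In the third case we use that $v^2=0$ and that $\ga_k(v\otimes v)=0$ for $k\ge2$.

The free divided power algebra in the statement has a basis of formal monomials $\prod_v z_{k_v}(v)$. The last formula makes it a connected coalgebra whose primitive part is $V$. Its map to $E$ is a coalgebra map which is injective on primitives, so it is injective. By Theorem~\ref{sc} the two spaces have the same dimension in each degree.
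\end{proof}

Thus the algebra $E(A)$, its derivation $\be$ and the maps $E(f)$ induced by homomorphisms $f:A\to A'$ are given by explicit formulas in terms of $A/pA$ and ${}_pA$.

\section{Cartan complexes}\label{s3}

\begin{defin}
Let $\mathcal B\subset E(A)$ consist of the chosen bases of all the $Y_\al$ and, if $p=2$, of the elements $q(u)$ for $u$ in the chosen basis of $U$. For $b\in\mathcal B$ take a Moore complex $M_b$ with basis $y_b,x_b$, where $\deg y_b=\deg b$ and $dy_b=px_b$. Put
$$P=P(A)\oplus\bigoplus_{b\in\mathcal B}M_b,\qquad X(A)=\Ga(P).$$
We call $X(A)$ the \emph{Cartan complex} of $A$.
\end{defin}

The complex $X(A)$ has finite rank in each degree, and its differential is divisible by $p$. Consider the map of divided power algebras $\ol{X(A)}\to E(A)$ given by the identifications of Section~\ref{s1} on $P(A)$ and by
$$y_b\mapsto b,\qquad x_b\mapsto\be b .$$
It is an isomorphism. For odd $p$ it takes the generators to a basis of $V$. For $p=2$ it takes them to the generators of Proposition~\ref{modp}, except that $\theta u$ is replaced by $\theta u+u\,\be u$. (Here we use the image under $\theta$ of the basis of $U$ as a basis of $\theta U$.) The extra term is a product of elements of lower degree, so the map is onto by induction, and it is bijective by a count of dimensions. From now on we identify $\ol{X(A)}$ with $E(A)$.

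\begin{defin}
A \emph{lifting} of $f:A\to A'$ is a homomorphism of $\Ga$-algebras $g:X(A)\to X(A')$ such that
\begin{itemize}
\item $g$ restricts to a map of resolutions $P(A)\to P(A')$ over $f$;
\item $g(y_b)\equiv E(f)b\pmod p$ for all $b\in\mathcal B$.
\end{itemize}
\end{defin}

Liftings exist. One chooses the map of resolutions and the elements $g(y_b)$ arbitrarily, subject to these conditions, and puts $g(x_b)=dg(y_b)/p$.

The second condition is quite explicit. If $b\in Y_\al$, then $E(f)b$ is given by the map $A_\al\to A'_\al$ induced by $f$. If $b=q(u)$ and $E(f)u=\sum c_iu_i$ in the basis of $U(A')$, then
\begin{equation}\label{rule}
g(y_{q(u)})\equiv\sum_ic_i\,y_{q(u_i)}+\sum_{i<j}c_ic_j\,u_iu_j\pmod 2 .
\end{equation}
Those $u_i$ which lie in critical summands are expressed through the generators of $X(A')$ by the relation $\theta v=x_{q(v)}+v\,\be v$, valid for basis elements $v$.

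\begin{theorem}\label{main}
There are homomorphisms of $\Ga$-algebras
$$\varphi_A:X(A)\to C(A)$$
which are chain homotopy equivalences and have the following property. For every homomorphism $f:A\to A'$ and every lifting $g$ of $f$, the maps $\varphi_{A'}\circ g$ and $C(f)\circ\varphi_A$ are chain homotopic.
\end{theorem}
\begin{proof}
Define a chain map $a:P\to C(A)$ as follows. On $P(A)$ it represents the identity of $A_{(p)}$ under \eqref{bottom}. On $M_b$ it represents $b$ under \eqref{moore}. Put $\varphi_A=\tilde a$.

The map induced by $\varphi_A$ on homology modulo $p$ preserves products and divided powers. On the generators it agrees with our identification $\ol{X(A)}=E(A)$, so it is this identification. Hence the cone of $\varphi_A$ is acyclic modulo $p$. Its homology groups are finitely generated over $\Zp$, so they vanish by Nakayama's lemma. As both complexes are free and bounded below, $\varphi_A$ is a homotopy equivalence.

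Now restrict $\varphi_{A'}\circ g$ and $C(f)\circ\varphi_A$ to $P$. On the summand $P(A)$ both maps induce $f$ on $H_n$, so they are homotopic by \eqref{bottom}. On a summand $M_b$ both send $y_b$ to a cycle modulo $p$ whose class is $E(f)b$, so they are homotopic by \eqref{moore}. Thus the two restrictions to $P$ are homotopic. Each of the two maps is a homomorphism of $\Ga$-algebras, hence is the extension of its restriction. They are therefore homotopic by Lemma~\ref{hom}.
\end{proof}

\begin{corol}
The homotopy class of a lifting depends only on $f$. With $f$ acting through any lifting, there are isomorphisms
\begin{align*}
H_*(K(A,n);B)&\simeq H_*(X(A)\otimes B),\\
H^*(K(A,n);B)&\simeq H^*\Hom(X(A),B),
\end{align*}
natural in $A$ and in the $\Zp$-module $B$. For $B=\Zp$ the first one is an isomorphism of rings. \qed
\end{corol}

For odd $p$ the complex $P$ is just a minimal resolution of the graded module
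$$A_{(p)}[n]\oplus\bigoplus_\al A_\al[\,|\al|\,],$$
where brackets indicate the degree. One may then lift $f$ summand by summand and apply $\Ga$.

The local descriptions determine the global one. A finitely generated abelian group $H$ is naturally the fibre product of all the $H_{(p)}$ over $H\otimes\mQ$. In our case the rational homology is the free graded commutative algebra on $(A\otimes\mQ)[n]$. The map to it from $H_*X(A)$ is induced by killing the summands $M_b$ and tensoring with $\mQ$.

\section{Integral homology}\label{s4}

Most of the Cartan complex contributes only torsion of order $p$, and this part can be written without any resolutions.

Split $P=P'\oplus P''$, where $P'$ is the sum of $P(A)$ and the $M_b$ with $b\in Y_\al$ for even $\al$. So $P'$ is a minimal resolution of
$$A_{(p)}[n]\oplus\bigoplus_{\al\text{ even}}A_\al[\,|\al|\,].$$
Put $G=G(A)=\Ga(P')$. A homomorphism $f$ gives a map $G(A)\to G(A')$, obtained by lifting $f$ to the resolution of each summand. The reduction $\ol G$ is the divided power subalgebra of $E$ generated by $V_n$, $V_{n+1}$ and the $V_\al,Y_\al$ with $\al$ even. It is a subfunctor of $E$. For odd $p$ it has a natural complement
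$$J=\ol G\otimes\Ga^+\Bigl(\bigoplus_{\al\text{ odd}}(V_\al\oplus Y_\al)\Bigr),$$
where $\Ga^+$ denotes the part of positive degree.

\begin{theorem}\label{int}
The map $H_*G(A)\to H_*G(A')$ depends only on $f$, so $H_*G$ is a functor of $A$. For every $p$ and $i$ there is a natural exact sequence
$$\ol G_{i+1}\longrightarrow H_iG\oplus(E_{i+1}/\be E_{i+2})\longrightarrow H_i(K(A,n);\Zp)\longrightarrow0,$$
where the first map is $z\mapsto(\partial z,z)$. If $p$ is odd, there is a natural isomorphism
$$H_i(K(A,n);\Zp)\simeq H_iG\oplus\be J_{i+1}.$$
\end{theorem}
\begin{proof}
As a complex, $X(A)=G\oplus T$, where $T=G\otimes\Ga^+(P'')$. Any of the maps $G(A)\to G(A')$ described above extends to a lifting of $f$. Since $H_*G(A')$ embeds in $H_*X(A')$, the first claim follows from Theorem~\ref{main}. It also follows that $H_*G$ is a subfunctor of $H_*X$.

For a summand $M_b$ of $P''$ the element $y_b$ is even, and
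$$d\ga_k(y_b)=p\,\ga_{k-1}(y_b)x_b .$$
So $\Ga^+(M_b)$ is a direct sum of Moore complexes. The tensor product of a Moore complex with any complex has homology killed by $p$. Hence $pH_*T=0$, and there are exact sequences
$$0\to H_{i+1}T\to\ol T_{i+1}\xrightarrow{\ \partial\ }H_iT\to0 .$$
It follows that reduction modulo $p$ identifies $H_iT$ with $\be\ol T_{i+1}$, and that $\partial$ induces an isomorphism $\ol T_{i+1}/\be\ol T_{i+2}\to H_iT$.

Since $\partial\be=0$, there is a natural map
$$H_iG\oplus(E_{i+1}/\be E_{i+2})\to H_iX(A),\qquad(h,z)\mapsto h-\partial z .$$
The decomposition $E=\ol G\oplus\ol T$ is compatible with $\be$ and $\partial$. By the preceding paragraph, the map is onto, and its kernel consists of the pairs $(\partial z,z)$ with $z\in\ol G_{i+1}$. This proves the exactness. Note that the naturality of $T$ has not been used.

If $p$ is odd, we can choose liftings which preserve both $P'$ and $P''$. Then the decomposition $H_*X=H_*G\oplus H_*T$ is natural, and $\ol T=J$.
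\end{proof}

\section{Torsion free case}\label{s5}

Let $A$ be free. Then only the indices with $m=n$ contribute, and no choices remain in Theorem~\ref{int}. Put
$$F(A)=\Ga(A_{(p)}[n]),\qquad L(A)=\bigoplus_{\al=(n,w)\text{ even}}A_{(p)}[\,|\al|\,].$$
Thus $F(A)$ is the divided power algebra of $A_{(p)}$ if $n$ is even, and its exterior algebra if $n$ is odd.

For a free module $L$ concentrated in positive even degrees, let
$$\Omega(L)=\Ga(L)\otimes\La(L[1]).$$
Give it the derivation $\delta$ which kills $\Ga(L)$ and is the identity $L[1]\to L$. This is the dual of the polynomial de Rham complex. Put
$$D(L)=\Ker\delta\,/\,p\im\delta .$$

\begin{theorem}\label{free}
For free $A$ the following isomorphisms are natural.
\begin{enumerate}
\item If $p$ is odd, then
$$H_*(K(A,n);\Zp)\simeq\bigl(F(A)\otimes D(L(A))\bigr)\oplus\be J .$$
\item If $p=2$, then $H_i(K(A,n);\mZ_{(2)})$ is the pushout of the diagram
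$$\bigl(F(A)\otimes D(L(A))\bigr)_i\xleftarrow{\ 1\otimes\delta\ }\ol G_{i+1}\longrightarrow E_{i+1}/\be E_{i+2},$$
where $\ol G=F(A)\otimes\Omega(L(A))\otimes\mF_2$.
\end{enumerate}
\end{theorem}
\begin{proof}
We can take $P(A)=A_{(p)}[n]$ and resolve each $A_\al=A/pA$ by $p:A_{(p)}\to A_{(p)}$. Then $G=F(A)\otimes\Omega(L(A))$, with the differential $1\otimes p\delta$ and the obvious action of homomorphisms. So $H_*G=F(A)\otimes D(L(A))$, and $\partial$ is induced by $1\otimes\delta$. Now apply Theorem~\ref{int}.
\end{proof}

On the factors of $J$ belonging to odd indices, $\be$ is the Koszul differential of $\La(V_\al)\otimes\Ga(Y_\al)$. For $n=3$ all the contributing indices are odd, so $L(A)=0$. This is the case treated in \cite{bmt}, where the twisted Koszul differential at the prime $2$ already appears.

\begin{exam}
Let $p=2$ and $n=4$. The indices of degree at most $15$ come from the words $\Sq^2$, $\Sq^4\Sq^2$ and $\Sq^6\Sq^3$. They have degrees $6$, $10$ and $13$, and the last one is critical. The group $E_{14}/\be E_{15}$ is spanned by the $q(u)$ and the products $uu'$, where $u,u'$ have degree $7$. It is the divided square $\Ga^2(A/2A)$ over $\mF_2$. The map $\partial$ takes its subfunctor $\La^2(A/2A)$ isomorphically onto $H_{13}G$. Hence
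$$H_{13}(K(A,4);\mZ_{(2)})\simeq\Ga^2(A/2A).$$
This is a non-split extension of $A/2A$ by $\La^2(A/2A)$. Without the quadratic term in \eqref{rule} we would get their direct sum.
\end{exam}

The formulas of Theorem~\ref{free} are graded by \emph{weight}. Give $A[n]$ weight $1$. Give all the summands belonging to a word of length $k$ weight $p^k$. Weights add in products, $\ga_j$ multiplies them by $j$, and $q$ doubles them. Let $L_iS^d(A,n)$ denote the Dold--Puppe derived functors of the $d$-th symmetric power.

\begin{corol}
For free $A$ and $n\ge2$, the functor $L_iS^d(A,n)\otimes\Zp$ is isomorphic to the part of degree $i$ and weight $d$ of the functor described in Theorem~\ref{free}.
\end{corol}
\begin{proof}
Let $R=S(K(A_{(p)}[n]))$, graded by the symmetric powers. By \eqref{bottom} there is a map of simplicial rings $R\to\Zp[K(A,n)]$ which is natural up to homotopy. The ring $R$ is the linearization of the infinite symmetric product of a wedge of $n$-spheres, its part of weight at most $d$ corresponding to the $d$-th symmetric product. So this map is a weak equivalence by the Dold--Thom theorem (cf.~\cite{do,bmt}). It gives $E$ a natural weight grading, compatible with $\be$, the products, the coproduct and the divided powers.

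Let $A=\mZ$. Nakaoka's theorem \cite{na} says that the kernel of the restriction from $H^*(K(\mZ,n);\mF_p)$ to the $d$-th symmetric product of $S^n$ is spanned by the monomials of weight greater than $d$ in the generators of Theorem~\ref{sc}, the weights being assigned as above. Therefore the lowest homogeneous components of these generators have the assigned weights and again generate freely. They are primitive and satisfy the same relations with $\be$, including \eqref{crit}.

Pulling them back along the homomorphisms $A\to\mZ$, we get a natural homogeneous substitute for $V^*$, for every free $A$. No other properties of $V^*$ were used in Sections \ref{s2}--\ref{s4}. Repeat those sections with this substitute and with $NR$ in place of $C(A)$. Then $\theta$ and $q$ double the weight, and $\varphi_A$ and the liftings can be chosen to preserve it.
\end{proof}

By the d\'ecalage isomorphisms, this also describes the derived functors $L_i\Ga^d(A,n)\simeq L_{i+2d}S^d(A,n+2)$ for all $i$, $d$ and $n\ge0$.

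\section{Higher degrees}\label{s6}

Drozd \cite{dr} proved that cubic functors are determined by their localizations, and he expected this to fail in degree $4$. He also found that $2$-divisible cubic functors have projective dimension $0$, $1$ or $\infty$. He predicted the same in a prime degree $p$, with all smaller primes inverted, as a consequence of a conjecture whose $p$-adic form was proved by Zimmermann \cite{zi}. We show that the first expectation is right, and that the second property holds in every degree with no prime inverted.

Let $\cM(r)$ be the category of functors of degree at most $r$ from finitely generated free abelian groups to finitely generated abelian groups. We allow constant functors, which split off as a direct factor. Denote by $I$ the augmentation ideal of a group ring, and put
$$Q_d(B)=\mZ[B^d]/I^{r+1}.$$
The functor $Q_d$ represents evaluation at $\mZ^d$ on $\cM(r)$, and $Q_r$ is a projective generator. So $\cM(r)$ is the category of finitely generated modules over
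$$\mathbf A=\mZ[\Mat(r,\mZ)]/I^{r+1},$$
where $I$ refers to the additive group of matrices and the product comes from their multiplication. This ring is free of finite rank over $\mZ$, and transposition is an anti-automorphism of it.

\begin{theorem}
Every object of $\cM(r)$ has projective dimension $0$, $1$ or $\infty$ in this category.
\end{theorem}
\begin{proof}
Fix $p$. We claim that every simple functor killed by $p$ embeds in some $Q_d/pQ_d$. This is clear for the constant one. If the functor has degree $d\ge1$, a non-zero linear form on its $d$-th cross-effect gives an embedding into $T^d(B)=(B/pB)^{\otimes d}$. So it is enough to embed $T^d$ for $d\le r$.

Choose $k_1,\dots,k_d\ge0$ so that $m=\sum p^{k_j}$ is as large as possible subject to $m\le r$. Then $m+(p-1)p^{k_j}>r$ for every $j$. For $b\in B$, let $[b]_j\in\mF_p[B^d]$ be the group element with $b$ in the $j$-th place and zeros elsewhere. Put
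$$\ell_j(b)=\sum_{i=1}^{p-1}\frac{(-1)^{i-1}}{i}\,([b]_j-1)^i .$$
This truncated logarithm is additive in $b$ modulo $I^p$. Hence its $p^{k_j}$-th power is additive modulo $I^{p^{k_j+1}}$. By the choice of the $k_j$, the product $\prod_j\ell_j(b_j)^{p^{k_j}}$ is additive in each $b_j$ modulo $I^{r+1}$. It therefore defines a morphism $T^d\to Q_d/pQ_d$. Its leading term lies in $I^m/I^{m+1}=S^m((B/pB)^d)$ and equals $\prod_jb_j^{p^{k_j}}$, with $b_j$ taken in the $j$-th copy of $B/pB$. So the morphism is injective, and the claim is proved.

By transposition, all simple $\mathbf A/p\mathbf A$-modules, both left and right, embed in projective ones. By Bass' criterion \cite[Theorem 6.3]{ba}, every $\mathbf A/p\mathbf A$-module of finite projective dimension is then projective.

Let $M$ be an $\mathbf A$-module of finite projective dimension, and let $N$ be its first syzygy. As $N$ is torsion free, $N/pN$ has finite projective dimension over $\mathbf A/p\mathbf A$. So it is projective, for every $p$. Hence $\Ext^1_{\mathbf A}(N,-)$ vanishes on all simple modules, and $N$ is projective.
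\end{proof}

Let $Q$ be the complement to the constant summand in $Q_1$, so $Q(B)=I/I^{r+1}$.

\begin{prop}
For $r\ge3$ there are at least $\prod_{k=3}^r\frac12\phi(k!)$ pairwise non-isomorphic functors in $\cM(r)$ which are isomorphic to $Q$ at every prime. Here $\phi$ is Euler's function. In particular, there are four such functors for $r=4$.
\end{prop}
\begin{proof}
The endomorphism ring of $Q$ is $\mathbf R_r=Q(\mZ)$, with the product induced by the multiplication of integers. The rule $[a]\mapsto(a,a^2,\dots,a^r)$ defines a ring homomorphism $\mathbf R_r\to\mZ^r$. The $k$-th power of $[1]-[0]$, taken in the group ring, goes to a vector whose first non-zero coordinate is the $k$-th one and equals $k!$. These powers form a basis. So the homomorphism is injective, and $\mathbf R_r$ is a fibre product of $\mathbf R_{r-1}$ and $\mZ$ over $\mZ/r!$.

The $j$-th and $(j+2)$-th coordinates are congruent modulo $3$ on $\mathbf R_r$. Hence for $r\ge2$ its only units are the images of $\pm[1]$ and $\pm[-1]$. The Mayer--Vietoris sequence of the fibre product now gives $\Pic\mathbf R_2=0$ and, for $r\ge3$, an exact sequence
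$$1\to(\mZ/r!)^\times/\{\pm1\}\to\Pic\mathbf R_r\to\Pic\mathbf R_{r-1}\to1 .$$
So the order of $\Pic\mathbf R_r$ is the number in the statement.

An invertible $\mathbf R_r$-module $W$ becomes free after localization at any prime $p$, since the localized ring is semi-local. Thus $Q\otimes_{\mathbf R_r}W$ is locally isomorphic to $Q$. Its value at $\mZ$, with the action of the endomorphisms of $\mZ$, is the module $W$. So non-isomorphic modules give non-isomorphic functors.
\end{proof}

\end{document}
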